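\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\renewcommand{\paragraph}[1]{\medskip\noindent\emph{#1}}
\newcommand{\FO}{\textsf{FO}}
\newcommand{\MSO}{\textsf{MSO}}
\newcommand{\CMSO}{\textsf{CMSO}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\inc}{\mathsf{inc}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\piece}[1]{\langle #1\rangle}

\title{Order-Invariant First-Order Graph Properties\\ Are Monadic Second-Order Definable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An order-invariant sentence may refer to a linear order on its input, provided that its truth does not depend on the choice of that order. Two upper bounds on such sentences are known for restricted graph classes, such as planar graphs and graphs of bounded tree-width: order-invariant first-order logic is contained in monadic second-order logic (\MSO), and order-invariant \MSO\ coincides with counting \MSO\ (\CMSO). In this paper, we prove the first bound for \emph{all} finite graphs and hypergraphs, where \MSO\ quantifies over sets of vertices and edges. In particular, order-invariant first-order logic is contained in guarded second-order logic over arbitrary finite structures. On classes of bounded degeneracy, sets of vertices suffice. We then extend the second bound to all classes that exclude a topological minor. Finally, we determine exactly the hereditary classes on which the second bound holds. The proofs borrow from tree-verifiable graph grammars the idea of decomposing a graph along one of its own spanning trees, and apply it with no bound on the width.
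\end{abstract}

\section{Introduction}

A finite structure that is stored in a computer always comes with a linear order on its elements. A query may use this order, as long as its answer is the same for every order. Such queries are called \emph{order-invariant}, and they are a basic notion of database theory and descriptive complexity~\cite{Libkin}. Over words and trees they are well understood: order-invariant first-order logic (\FO) is no stronger than \FO~\cite{BS}, and order-invariant monadic second-order logic (\MSO) has the same power as \CMSO, the extension of \MSO\ by modular counting~\cite{CouX}. Both statements fail for general structures, by examples of Gurevich (see~\cite{Libkin}) and of Ganzow and Rubin~\cite{GR}. Since order-invariance is an undecidable property of sentences, one would like to bound these logics by logics with an ordinary syntax.

In this paper, we study the following two bounds:
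\begin{enumerate}
\item[(I)] every order-invariant \FO\ property is \MSO-definable;
\item[(II)] every order-invariant \MSO\ property is \CMSO-definable.
\end{enumerate}
Benedikt and Segoufin~\cite{BS} obtained (I) for graphs of bounded degree and for graphs of bounded tree-width. Elberfeld, Frickenschmidt and Grohe~\cite{EFG} proved (I) and (II) for bounded tree-width and for graphs that exclude some $K_{3,\ell}$ as a minor, which covers the planar graphs. To our knowledge these are the most general results so far. They leave open whether (I) holds for all graphs, and whether either bound holds for every class that excludes a minor.

Our starting point is the work of Chimes, Iosif and Zuleger on \emph{tree-verifiable graph grammars}~\cite{CIZ}. The derivation tree of such a grammar is a spanning tree of the derived graph, in which vertices and edges alternate. A formula can therefore guess the derivation inside the graph. It cannot order the subtrees that are composed in parallel at a vertex, but it does not have to: it is enough to count them, up to a threshold and modulo a constant. The method applies to graphs of bounded \emph{embeddable tree-width}, a condition stronger than bounded tree-width. If we drop the bound on the width, however, then every connected graph has a decomposition of this shape, given by depth-first search. This raises the question of how much of the method survives when the interfaces between the parts are unbounded.

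\paragraph{Our contributions.}
Enough of it survives to answer both questions above. As in~\cite{CIZ}, formul{\ae} quantify over vertices and edges, unless we say otherwise.

First, we prove (I) for all finite graphs and hypergraphs (Corollary~\ref{cor:fo}). For relational structures, this places order-invariant \FO\ inside guarded second-order logic. On every class of bounded degeneracy, for instance on every class that excludes a minor, it places order-invariant \FO\ inside \MSO\ with quantification over vertices only.

The obstacle is that parallel subtrees with a large interface have unboundedly many logical types. These types cannot be guessed as labels. They can be compared by a formula, but the type of a subtree depends on the order chosen inside it, so sorting by types is a recursion of unbounded depth. We replace it by a recursion on the quantifiers of the given sentence. We sort all levels of the tree at once, one time for each quantifier, and show that the ties that remain are harmless.

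Second, we prove (II) for every class in which each sufficiently large vertex set $U$ has at most exponentially many components attached to all of $U$ (Theorem~\ref{thm:mso}). This includes all classes that exclude a topological minor. For classes closed under induced subgraphs the condition is also necessary. For classes closed under subgraphs, (II) holds if and only if the class excludes a topological minor (Corollary~\ref{cor:dichotomy}).

\paragraph{Related work.}
Depth-first spanning trees were used by Courcelle~\cite{CouX} and by Blumensath and Courcelle~\cite{BC} to define linear orders in \MSO. The comparison of siblings by the sets of ancestors to which they are attached comes from~\cite{BC}. In our setting there is in general no definable linear order. As a by-product, we also obtain a sufficient condition for the existence of one that is proved in~\cite{BC} only for special classes (Corollary~\ref{cor:order}).

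Sorting siblings by their types and discarding repetitions is a familiar technique when the interfaces are bounded~\cite{BS,EEH,EFG}, and we follow it in the proof of (II). Our negative results adapt the divisibility query of Ganzow and Rubin~\cite{GR}. Decompositions of bounded width can be defined in monadic second-order logic for bounded tree-width~\cite{BP} and, with counting allowed, for bounded clique-width~\cite{Sie}. We do not use these results, and our graphs have unbounded width in both senses. Restrictions of other kinds on invariant \FO\ are the locality theorem of Grohe and Schwentick~\cite{GS} and the collapse of successor-invariant \FO\ on graphs of bounded degree, due to Grange~\cite{Gra}.

\section{Preliminaries}

We write $[i,j]$ for $\{i,\ldots,j\}$. Two integers \emph{agree up to} $t\geq1$ if they are equal, or both at least $t$, or both at most $-t$. The subsets of a finite linear order are compared \emph{lexicographically}: $X<X'$ iff the least element of their symmetric difference belongs to $X'$. The proofs of our results are given in Appendix~\ref{app}.

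\paragraph{Graphs.}
We fix a finite alphabet of edge labels, each with an arity of at least one. A \emph{graph} $G$ has finitely many vertices and edges, which together form its nonempty set of \emph{elements}. Each edge has a label and is attached to a sequence of vertices, whose length is the arity of the label. We view $G$ as a structure on its elements, with a unary relation for each label and binary relations $\inc_i(e,v)$, meaning that $v$ is the $i$-th vertex of $e$. The \emph{incidence graph} $I(G)$ is the undirected graph on the elements in which $e$ and $v$ are joined if $\inc_i(e,v)$ for some $i$. We call the edges of $I(G)$ \emph{links}. The \emph{Gaifman graph} of $G$ joins two distinct vertices if some edge is attached to both.

A finite relational structure is identified with the graph that has one edge for each tuple of each relation. A \emph{simple graph} is a structure with one symmetric irreflexive binary relation. A simple graph is \emph{$d$-degenerate} if each of its nonempty subgraphs has a vertex of degree at most $d$. A class \emph{excludes a topological minor} if, for some $s$, none of its Gaifman graphs contains a subdivision of $K_s$. The Gaifman graphs of such a class have bounded degeneracy~\cite{Mader}.

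\paragraph{Monadic Second-Order Logic.}
The quantifiers of \FO\ range over elements, and those of \MSO\ also over sets of elements. \CMSO\ adds atoms that test the size of a set modulo a constant. On relational structures, \MSO\ in this sense is guarded second-order logic~\cite{GHO}. A sentence about a relational structure in the usual sense, with no access to tuples as elements, is called \emph{vertex-only}. Vertex-only sentences translate directly into our setting. On sparse structures there is a converse:

\begin{theorem}[\cite{CouXIV}, see also~\cite{Blu}]\label{thm:sparse}
Fix a finite relational signature and $d\in\mathbb{N}$. Over the finite structures whose Gaifman graph is $d$-degenerate, every \MSO\ (resp.\ \CMSO) sentence is equivalent to a vertex-only \MSO\ (resp.\ \CMSO) sentence.
\end{theorem}

Unary predicates that are later quantified existentially are called \emph{parameters}. A colouring of the links with a fixed number of colours can be stored in parameters: the colour of $\{e,v\}$ is recorded at $e$, under the least $i$ with $\inc_i(e,v)$.

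We write $\A\equiv_\rho\A'$ if two structures satisfy the same \MSO\ sentences of quantifier rank at most $\rho$, and call the classes of $\equiv_\rho$ \emph{$\rho$-types}. Over a finite signature there are finitely many $\rho$-types, each defined by a sentence. We use the Ehrenfeucht--Fra\"{\i}ss\'e games for \FO\ and \MSO~\cite{Libkin}. In the game for \CMSO\ with moduli dividing $q$, Duplicator must also ensure that corresponding sets have the same size modulo $q$.

\paragraph{Order-Invariance.}
A sentence that uses an additional binary symbol $<$ is \emph{order-invariant on} a class $\C$ if, for each $G\in\C$, it has the same truth value under all linear orders of the elements of $G$. It then defines a property of the graphs in $\C$. This notion covers vertex-only sentences that use an order on the vertices. Every \CMSO\ sentence is equivalent to an order-invariant \MSO\ sentence, because \MSO\ can count modulo a constant along an order.

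\section{Spanning Trees and Twins}

This section introduces the decomposition on which all our upper bounds rest. In a rooted forest, every node is an ancestor and a descendant of itself, and the roots are regarded as siblings.

\begin{definition}
A \emph{normal forest} of $G$ is a rooted spanning forest $F$ of $I(G)$ such that, for every link, one end is an ancestor of the other. For an element $y$, let $D(y)$ be the set of its descendants. The \emph{boundary} $B(y)$ is the set of elements outside $D(y)$ that are linked to an element of $D(y)$. Two elements are \emph{twins} if they have the same boundary.
\end{definition}

Depth-first search gives a normal forest of every graph. Its \emph{code} is the colouring that says, for each link, whether it belongs to $F$ and which end is the parent. \MSO\ can check that parameters form such a code, and can then define the ancestor relation, $D(y)$ and $B(y)$.

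The set $B(y)$ consists of proper ancestors of $y$, so it is linearly ordered, from the root downwards. It is empty if $y$ is a root, and otherwise its last element is the parent of $y$. Hence twins are siblings. Moreover, $D(y)$ is a connected component of $I(G)-B(y)$.

The bags $\{y\}\cup B(y)$ form a tree decomposition of each component of $I(G)$. As in the embeddable decompositions of~\cite{CIZ}, its backbone is a spanning tree that alternates between vertices and edges. The subtrees of twins are composed in parallel, with their common boundary as sources. Unlike in~\cite{CIZ}, the bags can be arbitrarily large.

\begin{example}\label{ex:bip}
Consider $K_{m,n}$ with $2\leq m\leq n$ and sides $u_1,\ldots,u_m$ and $w_1,\ldots,w_n$. A depth-first search may visit $u_1,w_1,u_2,\ldots,w_{m-1},u_m$, and then reach each of $w_m,\ldots,w_n$ by an edge from $u_m$. These $n-m+1$ edges are twins, with boundary $\{u_1,\ldots,u_m\}$.
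\end{example}

A \emph{sibling preorder} is a total preorder on each set of siblings. Its equivalence classes are its \emph{blocks}, and we \emph{refine} it by sorting the members of each block further. If all blocks are singletons, it is a \emph{sibling order}. A sibling order \emph{induces} a linear order on the elements, in which $y$ precedes its proper descendants, and $D(y)$ precedes $D(y')$ whenever $y$ is an earlier sibling of $y'$. Let $\preceq_0$ be the sibling preorder that compares the boundaries of siblings lexicographically, as subsets of their common chain of proper ancestors. It is \MSO-definable from the code of $F$, and its blocks are the classes of twins.

Let $\A$ be an expansion of $G$ by unary predicates. We write $\A\piece{y}$ for the substructure induced by $D(y)$, expanded by the unary predicates $\inc_i(b_j,\cdot)$ and $\inc_i(\cdot,b_j)$, where $b_j$ is the $j$-th element of $B(y)$. For twins, these structures have the same signature. Twins of the same type can take each other's place:

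\begin{lemma}\label{lem:swap}
Let $y,y'$ be twins with $\A\piece{y}\equiv_{\rho+1}\A\piece{y'}$, and let $\bar a$ be a tuple of elements outside $D(y)\cup D(y')$. Then for every $c\in D(y)$ there is $c'\in D(y')$ with $(\A,\bar a,c)\equiv_\rho(\A,\bar a,c')$.
\end{lemma}

The signature of $\A\piece{y}$ grows with $B(y)$, and so does the number of types. Nevertheless, one formula can sort twins by their types, because their boundary is already ordered:

\begin{lemma}\label{lem:types}
Fix $\rho$ and a finite set of unary predicates that includes those for the code of a normal forest. There is an \MSO\ formula which, in every expansion $\A$ of a graph by these predicates with a correct code, defines a total preorder on each class of twins, such that $y$ and $y'$ are tied iff $\A\piece{y}\equiv_\rho\A\piece{y'}$.
\end{lemma}

\section{Order-Invariant First-Order Logic}

In this section we prove (I) for all graphs. Fix a quantifier rank $r\geq1$ and let $h=2^r$. We construct a definable sibling preorder that is so fine that the rank-$r$ first-order theory of the induced order does not depend on how its ties are broken, and can be read off by \MSO.

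A first-order formula can see whether an element is close to an end of its block. We therefore decide in advance which elements these are. A \emph{marking} of a sibling preorder $\sqsubseteq$ gives each element $y$ a \emph{mark} $(f(y),g(y))\in[0,h]^2$ such that, for some sibling order that refines $\sqsubseteq$,
\begin{align*}
f(y)&=\min(h,\ \text{number of elements before $y$ in its block}),\\
g(y)&=\min(h,\ \text{number of elements after $y$ in its block}).
\end{align*}
This condition is first-order in $\sqsubseteq$. Indeed, it prescribes the multiset of marks in each block of size at most $2h$. In a larger block it says that $(j,h)$ and $(h,j)$ occur once for each $j<h$, and that all other marks are $(h,h)$. If we sort each block by increasing $f-g$, only elements with mark $(h,h)$ remain tied. So the two equations hold for \emph{every} sibling order that refines the result.

\begin{definition}\label{def:tower}
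An \emph{$r$-tower} over $G$ is a sequence $\A_0,\ldots,\A_r$ of expansions of $G$ by unary predicates, obtained as follows. The structure $\A_0$ is $G$ with the code of a normal forest, $\preceq_0$ is as above, and $\rho_0$ is the rank of a formula for the ancestor relation. For $i=0,\ldots,r-1$:
\begin{enumerate}
\item[A.] $\sqsubseteq_i$ is obtained by sorting each block of $\preceq_i$ by the $(\rho_i+1)$-type of $\A_i\piece{y}$, using Lemma~\ref{lem:types};
\item[B.] $\A_{i+1}$ is $\A_i$ together with a marking of $\sqsubseteq_i$;
\item[C.] $\preceq_{i+1}$ is obtained by sorting each block of $\sqsubseteq_i$ by increasing $f-g$, and $\rho_{i+1}=\rho_i+\kappa_i+1$.
\end{enumerate}
Here $\kappa_i$ is a constant, specified in the proof of Proposition~\ref{prop:tower}, that depends only on the alphabet, on $r$ and on the formula for $\sqsubseteq_i$. A linear order of the elements is \emph{compatible} with the tower if it is induced by a sibling order that refines $\preceq_r$.
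\end{definition}

By induction, $\preceq_i$ and $\sqsubseteq_i$ are defined in $\A_i$ by \MSO\ formul{\ae} that do not depend on $G$. Hence \MSO\ can check that parameters form an $r$-tower. Every graph has an $r$-tower, and every tower has a compatible order.

Twins that are tied in $\sqsubseteq_i$ need not have the same type in $\A_{i+1}$, let alone in the ordered graph. The point of the construction is that they are exchanged only in one round of a game, after which the game continues in $\A_i$. The tower is thus used from the top down, one level for each round.

\begin{proposition}\label{prop:tower}
Let $\A_0,\ldots,\A_r$ and $\A'_0,\ldots,\A'_r$ be $r$-towers over $G$ and $G'$, with compatible orders $<$ and $<'$. If $\A_r\equiv_{\rho_r}\A'_r$, then $(G,<)$ and $(G',<')$ satisfy the same \FO\ sentences of quantifier rank at most $r$.
\end{proposition}

This yields a statement about all first-order sentences, invariant or not:

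\begin{theorem}\label{thm:fo}
For every \FO\ sentence $\varphi$ that uses $<$, there is an \MSO\ sentence $\psi$ that does not use $<$, such that for every graph $G$:
\begin{itemize}
\item if $(G,<)\models\varphi$ for all linear orders $<$, then $G\models\psi$;
\item if $(G,<)\models\varphi$ for no linear order $<$, then $G\not\models\psi$.
\end{itemize}
\end{theorem}

Together with Theorem~\ref{thm:sparse}, we obtain our first main result:

\begin{corollary}\label{cor:fo}
Let $\C$ be any class of graphs. Every \FO\ sentence that is order-invariant on $\C$ is equivalent on $\C$ to an \MSO\ sentence. If $\C$ consists of relational structures whose Gaifman graphs have bounded degeneracy, then this sentence can be chosen vertex-only.
\end{corollary}

\section{Order-Invariant Monadic Second-Order Logic}

Ties cannot be ignored in the same way for \MSO. In Example~\ref{ex:bip}, an order turns the edges of $K_{m,n}$ into an $m\times n$ grid, on which \MSO\ can count the twins modulo $m$. We show that this is the only obstruction: it suffices that the twins with a large boundary are few enough to be ordered.

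\begin{definition}
Let $U$ be a set of vertices of $G$. A \emph{full component} of $U$ is a connected component of $I(G)-U$ that is linked to every vertex of $U$. A class $\C$ has \emph{exponential branching} if there are $p,a\geq1$ such that, in every $G\in\C$, every vertex set $U$ with $|U|\geq p$ has at most $a^{|U|}$ full components.
\end{definition}

Nothing is required of small sets. For a simple graph and $|U|\geq3$, the full components correspond to the components of $G-U$ that contain a neighbour of every vertex of $U$.

\begin{lemma}\label{lem:top}
Every class that excludes a topological minor has exponential branching.
\end{lemma}

To order exponentially many twins, we write a word on the links from each subtree to its boundary. Nested subtrees compete for the same links, and the proof of the next lemma shows how to give them disjoint sets of links in a definable way.

\begin{lemma}\label{lem:order}
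For every $a\geq1$ there is an \MSO\ formula $\chi(y,y')$ with parameters that has the following property. For every graph and every normal forest, there is a choice of the parameters for which $\chi$ linearly orders every class of twins that has at most $a^{|B|}$ members, where $B$ is its boundary.
\end{lemma}

The remaining twins have a bounded boundary. We treat them like the parallel compositions of a tree-verifiable grammar, by guessing finitely many labels and counting.

\begin{theorem}\label{thm:mso}
Let $\C$ have exponential branching. Every \MSO\ sentence that is order-invariant on $\C$ is equivalent on $\C$ to a \CMSO\ sentence.
\end{theorem}

The rest of this section shows that the hypothesis cannot be relaxed. We use the following pumping lemma, in a form that makes the threshold explicit.

\begin{lemma}\label{lem:pump}
Let $H_n$ consist of a fixed part and $n$ copies of a piece with $s$ elements. Suppose that all copies are linked to the fixed part in the same way, and that no two copies are linked to each other. If $n\geq 2\,(2^s(q+1))^r$, then $H_n$ and $H_{n+q}$ satisfy the same \CMSO\ sentences of rank at most $r$ whose moduli divide $q$.
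\end{lemma}

\begin{theorem}\label{thm:lower}
In each of the following cases, some \MSO\ sentence that is order-invariant on all simple graphs is not equivalent on the class $\C$ of simple graphs to any \CMSO\ sentence:
\begin{enumerate}
\item $\C$ is closed under induced subgraphs and does not have exponential branching;
\item $\C$ is closed under subgraphs and excludes no topological minor;
\item $\C=\{K_{m,n}\mid n\leq F(m)\}$, where for every $a$ we have $F(m)>a^m$ for infinitely many $m$.
\end{enumerate}
In the second case the sentence can be chosen vertex-only.
\end{theorem}

Theorems~\ref{thm:sparse}, \ref{thm:mso} and~\ref{thm:lower} and Lemma~\ref{lem:top} combine to give our second main result:

\begin{corollary}\label{cor:dichotomy}
Let $\C$ be a class of simple graphs that is closed under induced subgraphs. Then the following are equivalent:
\begin{itemize}
\item order-invariant \MSO\ and \CMSO\ define the same properties on $\C$;
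\item $\C$ has exponential branching.
\end{itemize}
If $\C$ is closed under subgraphs, then they hold iff $\C$ excludes a topological minor, and this is also the condition under which the vertex-only versions of the two logics coincide on $\C$.
\end{corollary}

\section{Comparison with Earlier Results}

Classes of bounded degree, classes of bounded tree-width and classes without a $K_{3,\ell}$ minor all exclude a topological minor. Hence Corollary~\ref{cor:fo} and Theorem~\ref{thm:mso}, with Theorem~\ref{thm:sparse}, contain the cases of (I) and (II) recalled in the introduction, in their vertex-only form. The next example shows that the extension is strict.

\begin{example}
Take the $n\times n$ grid and add $n$ vertices, all adjacent to the same three grid vertices. These graphs have unbounded degree and tree-width, and contain $K_{3,n}$. They have no $K_8$ minor, since deleting three vertices makes them planar, so both (I) and (II) hold for them. On the class of all subdivisions of simple graphs in which every edge is subdivided, together with their subgraphs, (II) fails by Theorem~\ref{thm:lower}. This class is $2$-degenerate, so (I) still holds, with vertex-only \MSO.
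\end{example}

Both bounds are trivial on classes where \MSO\ defines a linear order with parameters. The graphs of the example admit no such definition, because for large $n$ every choice of parameters is preserved by an automorphism that exchanges two of the added vertices. Blumensath and Courcelle~\cite{BC} relate the existence of a definable order to the number of components left by deleting a vertex set. They show that an exponential bound on this number suffices for special classes, such as split graphs, and leave the general case open. It follows from Lemma~\ref{lem:order}:

\begin{corollary}\label{cor:order}
For every $a\geq1$ there is an \MSO\ formula that, with suitable parameters, linearly orders every simple graph $G$ in which $G-S$ has at most $a^{|S|}$ components for all vertex sets $S$.
\end{corollary}

\section{Conclusions}

We used a spanning tree of a graph as the backbone of a decomposition of unbounded width. This shows that every order-invariant first-order property of graphs is \MSO-definable. It also identifies the hereditary classes on which an invariant order gives \MSO\ nothing but modular counting. Our proofs use sets of edges to store the tree. For dense structures, we do not settle whether order-invariant \FO\ is contained in vertex-only \MSO. Nor do we settle whether it collapses to \FO\ on graphs of bounded degree or bounded tree-width.

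\begin{thebibliography}{99}
\bibitem{BS} M.~Benedikt and L.~Segoufin. Towards a characterization of order-invariant queries over tame graphs. \emph{J. Symb. Log.}, 74(1), 2009.
\bibitem{Blu} A.~Blumensath. Guarded second-order logic, spanning trees, and network flows. \emph{Log. Methods Comput. Sci.}, 6(1), 2010.
\bibitem{BC} A.~Blumensath and B.~Courcelle. Monadic second-order definable graph orderings. \emph{Log. Methods Comput. Sci.}, 10(1), 2014.
\bibitem{BP} M.~Boja\'nczyk and M.~Pilipczuk. Definability equals recognizability for graphs of bounded treewidth. In \emph{LICS}, 2016.
\bibitem{CIZ} M.~Chimes, R.~Iosif, and F.~Zuleger. Tree-verifiable graph grammars. In \emph{LPAR}, 2024. arXiv:2402.17015.
\bibitem{CouX} B.~Courcelle. The monadic second-order logic of graphs X: Linear orderings. \emph{Theor. Comput. Sci.}, 160, 1996.
\bibitem{CouXIV} B.~Courcelle. The monadic second-order logic of graphs XIV: Uniformly sparse graphs and edge set quantifications. \emph{Theor. Comput. Sci.}, 299, 2003.
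\bibitem{EEH} K.~Eickmeyer, M.~Elberfeld, and F.~Harwath. Succinctness of order-invariant logics on depth-bounded structures. \emph{ACM Trans. Comput. Log.}, 18(4), 2017.
\bibitem{EFG} M.~Elberfeld, M.~Frickenschmidt, and M.~Grohe. Order invariance on decomposable structures. In \emph{LICS}, 2016.
\bibitem{GR} T.~Ganzow and S.~Rubin. Order-invariant MSO is stronger than counting MSO in the finite. In \emph{STACS}, 2008.
\bibitem{GHO} E.~Gr\"adel, C.~Hirsch, and M.~Otto. Back and forth between guarded and modal logics. \emph{ACM Trans. Comput. Log.}, 3(3), 2002.
\bibitem{Gra} J.~Grange. Successor-invariant first-order logic on classes of bounded degree. \emph{Log. Methods Comput. Sci.}, 17(3), 2021.
\bibitem{GS} M.~Grohe and T.~Schwentick. Locality of order-invariant first-order formulas. \emph{ACM Trans. Comput. Log.}, 1(1), 2000.
\bibitem{Libkin} L.~Libkin. \emph{Elements of Finite Model Theory}. Springer, 2004.
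\bibitem{Mader} W.~Mader. Homomorphieeigenschaften und mittlere Kantendichte von Graphen. \emph{Math. Ann.}, 174, 1967.
\bibitem{Sie} S.~Siebertz. Definable decompositions for graphs of bounded cliquewidth. arXiv:2611.36387, 2026.
\end{thebibliography}

\appendix
\section{Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:swap}]
If $y=y'$, take $c'=c$. Otherwise choose $c'$ with $(\A\piece{y},c)\equiv_\rho(\A\piece{y'},c')$. In the $\rho$-round game on $(\A,\bar a,c)$ and $(\A,\bar a,c')$, Duplicator plays three games side by side. She matches $D(y)$ on the left with $D(y')$ on the right, using the equivalence just obtained. She matches $D(y')$ on the left with $D(y)$ on the right, using $\A\piece{y'}\equiv_\rho\A\piece{y}$. On the remaining elements she plays the identity. A set move is split into its three parts.

There is no link between $D(y)$ and $D(y')$. All other links that leave these sets end in the common boundary, and they are recorded by the unary predicates of $\A\piece{y}$ and $\A\piece{y'}$. So the final position is a partial isomorphism.
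\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:types}]
We prove a more general claim by induction on $\rho$. For every list $\bar z$ of element and set variables, some \MSO\ formula defines a total preorder on the pairs $(y,\bar z)$, where $y$ ranges over a class of twins and $\bar z$ takes values in $D(y)$, such that two pairs are tied iff the structures $(\A\piece{y},\bar z)$ have the same $\rho$-type. Let $B$ be the boundary of the class.

A $0$-type consists of a fixed finite list of data. These are the truth values of the atoms over $\bar z$ in the signature of $\A$, and the sets $\{b\in B\mid\inc_i(b,z)\}$ and $\{b\in B\mid\inc_i(z,b)\}$ for each $i$ and each element variable $z$. We compare two lists at the first entry where they differ, comparing subsets of the chain $B$ lexicographically. This is \MSO-definable.

A $(\rho+1)$-type corresponds to a pair of sets: the $\rho$-types of all extensions of $\bar z$ by one element of $D(y)$, and the $\rho$-types of all extensions by one subset of $D(y)$. By induction, the $\rho$-types of either kind that occur in the class are linearly ordered by a formula. We compare the first sets lexicographically and, if they are equal, the second sets. If $S$ and $S'$ are the sets for $(y,\bar z)$ and $(y',\bar z')$, then $S<S'$ says: some extension of $\bar z'$ has a type that no extension of $\bar z$ has, and this type is smaller than the type of every extension of $\bar z$ that is not the type of an extension of $\bar z'$. This quantifies only over elements or subsets of $D(y)$ and $D(y')$, so it is \MSO-definable.
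\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tower}]
The \emph{position} of an element is its index among its siblings, in the sibling order that induces $<$. If neither of $u,v$ is an ancestor of the other, they have unique ancestors $u^*\neq v^*$ that are siblings. We let $\Delta(u,v)$ be the position of $v^*$ minus the position of $u^*$. Otherwise we let $\Delta(u,v)=0$. Then $u<v$ iff $u$ is a proper ancestor of $v$ or $\Delta(u,v)>0$. We use the same notation in $G'$.

Tuples $\bar a$ in $G$ and $\bar a'$ in $G'$ of length $r-i$ are \emph{$i$-similar} if
\begin{enumerate}
\item[(a)] $(\A_i,\bar a)\equiv_{\rho_i}(\A'_i,\bar a')$, and
\item[(b)] $\Delta(a_j,a_l)$ and $\Delta(a'_j,a'_l)$ agree up to $2^i$, for all $j,l$.
\end{enumerate}
The empty tuples are $r$-similar. Two $0$-similar tuples form a partial isomorphism of $(G,<)$ and $(G',<')$, because they agree on the atoms of the graph, on the ancestor relation and on the signs of $\Delta$. By symmetry, it thus suffices to prove the following: if $\bar a,\bar a'$ are $(i+1)$-similar and $c$ is an element of $G$, then there is $c'$ such that $\bar ac,\bar a'c'$ are $i$-similar.

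\paragraph{Profiles.}
Call an element \emph{free} if it is not an ancestor of any $a_j$. If $c$ is free, let $y$ be its highest free ancestor. Let $J$ be the set of those $j$ for which $a_j$ descends from a sibling of $y$, and call that sibling $y_j$. Blocks and marks refer to $\sqsubseteq_i$ and its marking. The \emph{profile} of $(\bar a,c)$ records the ancestor relation on the entries of $\bar ac$ and, if $c$ is free, also:
\begin{itemize}
\item the set $J$, and which $a_l$ descend from the parent of $y$;
\item the equalities among the $y_j$, their marks, and the comparisons under $\sqsubseteq_i$ among $y$ and the $y_j$;
\item the size of the block of $y$ and, for each $j\in J$, the number of siblings strictly between $y$ and $y_j$ in $\sqsubseteq_i$, all truncated at $h$.
\end{itemize}
There are finitely many profiles. Each is defined in $\A_{i+1}$ by an \MSO\ formula that depends only on the alphabet, on $r$ and on the formula for $\sqsubseteq_i$. The constant $\kappa_i$ of Definition~\ref{def:tower} is the largest rank of these formul{\ae}.

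By (a) there is $c''$ with $(\A_{i+1},\bar a,c)\equiv_{\rho_i+\kappa_i}(\A'_{i+1},\bar a',c'')$. So $(\bar a,c)$ and $(\bar a',c'')$ have the same profile, and
\begin{equation}\label{eq:type}
(\A_i,\bar a,c)\equiv_{\rho_i}(\A'_i,\bar a',c'').
\end{equation}

\paragraph{The element $c$ is not free.}
Let $c$ be an ancestor of $a_l$. For each $j$, either one of $c,a_j$ is an ancestor of the other, and $\Delta(c,a_j)=0$, or else $\Delta(c,a_j)=\Delta(a_l,a_j)$. The same alternative applies to $c''$ and $a'_j$. So $c'=c''$ satisfies (a) and (b).

\paragraph{The element $c$ is free.}
Let $y''$ and $y'_j$ be defined from $(\bar a',c'')$ as $y$ and $y_j$ are defined from $(\bar a,c)$. Let $\beta$ and $\beta'$ be the blocks of $y$ and $y''$. The sibling orders refine $\preceq_{i+1}$, so these blocks are intervals of positions, and the marks give the correct truncated distances to their ends. We will choose a free $y'\in\beta'$ at suitable distances from the $y'_j$, and then move $c''$ into $D(y')$.

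The \emph{landmarks} of $\beta$ are the position just before $\beta$, the position just after $\beta$, and the positions of those $y_j$ that lie in $\beta$. The landmarks of $\beta'$ are defined likewise, and correspond to those of $\beta$ because the profiles are equal. Put $t=2^i$, so that $2t\leq h$. The difference of any two landmarks of $\beta$ agrees up to $2t$ with the corresponding difference in $\beta'$. For distinct $y_j,y_l$ this is (b). For $y_j$ and an outer landmark it follows from the mark of $y_j$. For the two outer landmarks it follows from the truncated size of the block.

Identify siblings with their positions. Then $y$ lies strictly between two consecutive landmarks $u<v$. Let $u'<v'$ be the corresponding consecutive landmarks of $\beta'$. If $v-u<2t$, then $v'-u'=v-u$, and we put $y'=u'+(y-u)$. Otherwise both gaps are at least $2t$, and we put
\[
y'=\begin{cases}u'+(y-u)&\text{if } y-u<t,\\ v'-(v-y)&\text{if } v-y<t,\\ u'+t&\text{otherwise.}\end{cases}
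\]
In all cases $u'<y'<v'$, so $y'$ is a free member of $\beta'$. Moreover, the differences between $y$ and the landmarks of $\beta$ agree up to $t$ with those between $y'$ and the landmarks of $\beta'$.

The elements $y'$ and $y''$ are free and lie in the same block of $\sqsubseteq_i$. So they are twins with $\A'_i\piece{y'}\equiv_{\rho_i+1}\A'_i\piece{y''}$, and $\bar a'$ avoids $D(y')\cup D(y'')$. Lemma~\ref{lem:swap} gives $c'\in D(y')$ with $(\A'_i,\bar a',c')\equiv_{\rho_i}(\A'_i,\bar a',c'')$. With~\eqref{eq:type}, this proves (a) for $\bar ac$ and $\bar a'c'$.

For (b), we show that $\Delta(c,a_j)$ and $\Delta(c',a'_j)$ agree up to $t$.
\begin{itemize}
\item If $j\in J$ and $y_j\in\beta$, this holds by the choice of $y'$.
\item Suppose that $j\in J$ and $y_j$ lies after $\beta$; the case where it lies before $\beta$ is symmetric. Then $\Delta(c,a_j)$ is the sum of three nonnegative numbers: the distance from $y$ to the landmark after $\beta$, the number of siblings between $\beta$ and the block of $y_j$, and the number of elements before $y_j$ in its block. The first agrees up to $t$ with its counterpart by the choice of $y'$, and the other two by the equality of the profiles. Hence so does the sum.
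\item If $j\notin J$ and $a_j$ is an ancestor of $c$, then it is a proper ancestor of $y$. So $a'_j$ is a proper ancestor of $y''$, and hence of $y'$. Both values are $0$.
\item In the remaining case, $y$ has a parent, which is neither an ancestor nor a descendant of $a_j$. This parent is not free, so some $a_l$ descends from it. Then $\Delta(c,a_j)=\Delta(a_l,a_j)$, and likewise $\Delta(c',a'_j)=\Delta(a'_l,a'_j)$. These agree by (b) for $\bar a,\bar a'$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fo}]
Let $\varphi$ have rank at most $r$, where $r\geq1$. Let $\Theta$ be the set of the $\rho_r$-types of the structures $\A_r$, taken over all $r$-towers, over any graph, that have a compatible order satisfying $\varphi$. This set is finite. Let $\psi$ say that there are parameters that form an $r$-tower whose last structure has a type in $\Theta$.

If $G\models\psi$, take such a tower and any compatible order. By Proposition~\ref{prop:tower}, this order satisfies $\varphi$. If $G\not\models\psi$, take any $r$-tower over $G$ and any compatible order. The type of the tower is not in $\Theta$, so this order does not satisfy $\varphi$.
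\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:top}]
Suppose that $|U|\geq s$ and that $U$ has at least $\binom{s}{2}$ full components. Choose $s$ vertices of $U$ and assign a different full component to each pair of them. Join each pair by a path of $I(G)$ through its component. The vertices on these paths form internally disjoint paths of the Gaifman graph, and thus a subdivision of $K_s$. So if such subdivisions are excluded, where $s\geq2$, we can take $p=s$ and $a=\binom{s}{2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:order}]
Besides the code of the forest, the parameters select one \emph{leader} in each class of twins, and colour the links with colours from $[1,a]$.

For an element $y$ and $b\in B(y)$, we define a downward path that starts at $y$ and visits only elements $x$ with $b\in B(x)$. If the current element $x$ is linked to $b$, we stop. Otherwise some child of $x$ has $b$ in its boundary. Among the classes of twins that consist of such children, we take the $\preceq_0$-least one and move to its leader. Let $u$ be the last element of the path, and let $\ell(y,b)$ be the link $\{u,b\}$. The map $\ell$ is \MSO-definable, because a formula can test the rule at each element of the forest path from $y$ to $u$.

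The map $\ell$ is injective on the pairs $(y,b)$ in which $y$ is not a leader. Indeed, $b$ is the upper end of the link and $u$ is its lower end. All elements of the path after $y$ are leaders, so $y$ is the lowest ancestor of $u$ that is not a leader.

Let $w_y\colon B(y)\to[1,a]$ map $b$ to the colour of $\ell(y,b)$. By injectivity, we can choose the colouring so that the words $w_y$ of all non-leaders take any prescribed values. In each class with boundary $B$ and at most $a^{|B|}$ members, we prescribe distinct words. The formula $\chi$ puts the leader first, and compares two other twins by the colours of their words at the highest element of $B$ where they differ.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mso}]
Let $p$ and $a$ witness exponential branching, where we may assume that $a$ is at least the largest arity of a label. Let $\varphi$ be an \MSO\ sentence of rank $r$ that is order-invariant on $\C$. Given a normal forest, call $y$ \emph{narrow} if $|B(y)|<p$, and \emph{wide} otherwise.

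In a graph from $\C$, a class of wide twins with boundary $B$ has at most $a^{|B|}$ members. If $B$ consists of vertices, this is because the sets $D(y)$ are full components of $B$. If $B$ contains an edge, it is because each of the disjoint sets $D(y)$ contains a vertex of that edge.

For each $k<p$, consider the linearly ordered structures over the signature of $G\piece{y}$ with $|B(y)|=k$. The \emph{sum} of two such structures is their disjoint union, with the first placed before the second. By combining strategies, the $r$-type of a sum depends only on the $r$-types of the summands. So these types form a finite semigroup. Choose $t,q\geq1$ such that $\theta^{n+q}=\theta^n$ for all $n\geq t$ and all elements $\theta$ of these $p$ semigroups. Let $\red(n)=n$ for $n<t$. For $n\geq t$, let $\red(n)$ be the number in $[t,t+q-1]$ that is congruent to $n$ modulo $q$.

\paragraph{Certificates.}
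A \emph{certificate} for $G$ consists of the following parameters:
\begin{enumerate}
\item the code of a normal forest, and parameters for which the formula $\chi$ of Lemma~\ref{lem:order} linearly orders each class of wide twins;
\item a label $\theta(y)$ for each narrow $y$, taken from the semigroup for $k=|B(y)|$; a maximal set of narrow twins with the same label is a \emph{group};
\item in each group, of size $n$ say, a numbering of $\red(n)$ members by $1,\ldots,\red(n)$; the other members are \emph{dropped}.
\end{enumerate}
These data define a sibling preorder $\preceq$ that refines $\preceq_0$. Wide twins are sorted by $\chi$. Narrow twins are sorted by their labels, in a fixed order, and then by their numbers, with the dropped members last in their group. Only dropped elements can be tied with another element.

Let $K(y)$ consist of $y$ and the sets $K(z)$ for the children $z$ of $y$ that are not dropped. Let $K$ be the union of the sets $K(y)$ for the roots $y$ that are not dropped. Thus $u\in K(y)$ iff $u\in D(y)$ and no element other than $y$ on the path from $y$ to $u$ is dropped. The sets $K(y)$ and $K$ are \MSO-definable, and $\preceq$ induces an \MSO-definable linear order on each of them. The last requirement on a certificate is:
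\begin{enumerate}
\item[4.] for each narrow $y$, the label $\theta(y)$ is the $r$-type of the ordered restriction of $G\piece{y}$ to $K(y)$.
\end{enumerate}
Conditions 1 and 2 are expressible in \MSO, and condition 3 in \CMSO. Condition 4 is expressed in \MSO\ by naming the fewer than $p$ elements of $B(y)$ and relativizing the sentence for $\theta(y)$ to $K(y)$.

Every $G\in\C$ has a certificate. Lemma~\ref{lem:order} provides item 1, and we choose the rest from the leaves upwards. Once the narrow proper descendants of $y$ are labelled and numbered, $K(y)$ and its order are known, and condition 4 determines $\theta(y)$.

\paragraph{Correctness.}
Fix a certificate and let $<$ be induced by a sibling order that refines $\preceq$. All structures below are ordered by $<$. We show by induction on the height that, for every element $y$, narrow or wide, $G\piece{y}$ has the same $r$-type as its restriction to $K(y)$.

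The structure $G\piece{y}$ consists of $y$, followed by the intervals $D(z)$ for the children $z$ of $y$. There are no links between different intervals. Since $B(z)\subseteq B(y)\cup\{y\}$, the links from $D(z)$ to $y$ and the boundary predicates of $G\piece{y}$ on $D(z)$ are determined by the predicates of $G\piece{z}$. The same holds for the union of the intervals of a group. So we can replace any such interval, or union, by an ordered structure of the same $r$-type over the signature of $G\piece{z}$, without changing the $r$-type of the whole: Duplicator plays her strategy on the replaced part and the identity elsewhere.

By induction, we may thus replace each $D(z)$ by $K(z)$. By condition 4, a group of $n$ children with label $\theta$ then contributes a sum of type $\theta^n=\theta^{\red(n)}$. So we may also delete its dropped members. What remains is the restriction to $K(y)$, which completes the induction. The same argument, applied to the roots, shows that $(G,<)$ has the same $r$-type as its restriction to $K$.

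The required \CMSO\ sentence says that there is a certificate for which $\varphi$ holds in the restriction to $K$, with its definable order. For $G\in\C$ a certificate exists. For every certificate, this restriction satisfies $\varphi$ iff $(G,<)$ does, and the latter does not depend on $<$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pump}]
Let $t_i=2\,(2^s(q+1))^i$, so that $t_i\geq2$ and $t_{i+1}\geq2^s(t_i+q)$. We treat an element move as the choice of a singleton set. The \emph{pattern} of a copy is the list of its intersections with the sets chosen so far. With $i$ rounds left, Duplicator maintains the following invariant. The chosen sets agree on the fixed part. For each pattern, the numbers of copies with this pattern in the two structures are equal, or are both at least $t_i$ and congruent modulo $q$. This holds initially, with $i=r$.

With $i+1$ rounds left, a move of Spoiler splits each pattern into at most $2^s$ new ones. If the two numbers for the old pattern are equal, Duplicator copies the split. Otherwise both are at least $t_{i+1}$, so Spoiler uses some new pattern at least $t_i$ times. For a new pattern that he uses $k$ times, she takes $k$ copies if $k<t_i$, and otherwise the number of copies in $[t_i,t_i+q-1]$ that is congruent to $k$. This uses fewer than $t_{i+1}$ copies. The number of copies left over is a multiple of $q$, and she gives them a pattern that Spoiler used at least $t_i$ times.

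Since $t_i\geq2$, singletons are answered by singletons. At the end, the invariant gives a partial isomorphism, and corresponding sets have congruent sizes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
In this proof, components and degrees refer to the simple graph itself. A set $C$ of vertices outside $U$ \emph{covers} $U$ if it is connected and contains a neighbour of each vertex of $U$. Call a nonempty vertex set $U$ a \emph{base} of $G$ if $G-U$ is nonempty and each of its components is an inclusion-minimal cover of $U$. Let $\Pi$ be the property that $G$ has a base $U$ for which $|U|$ divides the number of components of $G-U$.

\paragraph{The property $\Pi$ is order-invariant \MSO.}
Being a base is \MSO-definable. Given an order, regard the vertices of $U$ as rows and the components as columns, the latter being ordered by their least vertices. Represent the cell $(u,C)$ by the least edge from $u$ to $C$. Consider the least set of cells that contains the cell in the first row and first column, and is closed under moving to the next column and, cyclically, to the next row. This set is \MSO-definable. It contains the cell in the last row and last column iff $|U|$ divides the number of columns.

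Let $\Pi_1$ be defined like $\Pi$, with the further requirement that no vertex outside $U$ has two neighbours in $U$. Then $(u,C)$ can be represented by the least neighbour of $u$ in $C$. So $\Pi_1$ is defined by a vertex-only order-invariant sentence.

\paragraph{The base is determined.}
If $U$ is a base with $n$ components, each vertex of $U$ has degree at least $n$. Each vertex $v$ of a component $C$ has degree at most $2|U|$. To see this for $|C|\geq2$, take a spanning tree of $C$ that contains all edges of $C$ at $v$. By minimality, each of its leaves is the only neighbour in $C$ of some vertex of $U$. So the tree has at most $|U|$ leaves, and $v$ has at most $|U|$ neighbours in $C$.

Now let $U$ be a base of size $m$ with $n>4m$ components. Let $U'$ be a base with $n'$ components, where $|U'|$ divides $n'$, so that $|U'|\leq n'$. We claim that $U'=U$. If some vertex of $U$ is outside $U'$, its degree shows that $2|U'|\geq n>4m$. Then $U'$ has a vertex outside $U$, and this vertex has degree at least $n'\geq|U'|>2m$, which is impossible. So $U\subseteq U'$. If $U'\setminus U$ contains a vertex, its degree shows that $|U'|\leq n'\leq 2m$. But then at least $n-2m>2m$ components of $G-U$ avoid $U'$ and are components of $G-U'$, a contradiction.

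Hence such a graph has the property $\Pi$ iff $m$ divides $n$. The same is true for $\Pi_1$ if $U$ satisfies the further requirement.

\paragraph{Case 1.}
Let $\psi$ be a \CMSO\ sentence of rank $r$ whose moduli divide $q$, and fix $m>\max(q,2)$. Since $\C$ does not have exponential branching, it contains graphs with a set of at least $m$ vertices that has arbitrarily many full components. Keep $m$ of these vertices as the set $U$, and shrink each full component to a minimal cover of $U$. By closure under induced subgraphs, $\C$ contains graphs with a base $U$ of size $m$ and arbitrarily many components.

View each component, together with its incident edges, as a \emph{piece}, with unary predicates for its links to the $m$ vertices of $U$. There are finitely many types of pieces for \CMSO\ of rank $r$ with moduli dividing $q$. Fix a representative of each type, and let $s$ be the largest size of a representative. Let $n$ be a multiple of $m$ with $n>4m$ and $n\geq2\,(2^s(q+1))^r$.

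Take a graph in $\C$ with a base of size $m$ and so many components that $n+q$ of them have the same type. Let $G_n,G_{n+q}\in\C$ be induced by $U$ together with $n$, resp.\ $n+q$, of these components. By combining strategies, replacing every piece by the representative does not change the truth of $\psi$. So by Lemma~\ref{lem:pump}, $\psi$ has the same truth value on $G_n$ and $G_{n+q}$. But $m$ divides $n$ and does not divide $n+q$, so only $G_n$ has the property $\Pi$.

\paragraph{Case 2.}
The class contains subdivisions of arbitrarily large complete graphs. By routing each edge through an additional branch vertex, we see that it contains, for all $m\geq3$ and all $n$, a subdivision of $K_{m,n}$ in which every edge is subdivided. The $m$ branch vertices of the first side form a base, and no other vertex has two neighbours in it. The argument of Case 1 applies to these graphs, with $\Pi_1$ in place of $\Pi$.

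\paragraph{Case 3.}
In $K_{m,n}$ the first side is a base. All pieces are isomorphic and have $s=2m+1$ elements, namely a vertex and its edges in both directions. Given $\psi$, $r$ and $q$ as above, choose $a$ such that $2\,(2^{2m+1}(q+1))^r+5m+q\leq a^m$ for all $m\geq1$. Then choose $m>\max(q,2)$ with $F(m)>a^m$. Let $n$ be the least multiple of $m$ that exceeds $4m$ and is at least the threshold of Lemma~\ref{lem:pump}. Then $n+q\leq a^m$, so $K_{m,n}$ and $K_{m,n+q}$ belong to $\C$. They agree on $\psi$ and differ on $\Pi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:order}]
Take a normal forest of $G$ and a class of twins with boundary $B$. If $B$ is empty, the class has one member, since $G$ is connected. If $B$ contains an edge, it has at most two members. Otherwise its members give distinct full components of $B$. Each of these corresponds to a component of $G-B$ or, when $|B|=2$, is one of the at most two directed edges inside $B$. In all cases the class has at most $(a+2)^{|B|}$ members. By Lemma~\ref{lem:order}, applied with $a+2$, a fixed formula refines $\preceq_0$ to a sibling order for suitable parameters. The induced linear order is \MSO-definable.
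\end{proof}

\end{document}
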